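\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\lt}{\mathcal{L}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\EG}{\boldsymbol{\Gamma}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}
\title[Sharp resonances of finite covers]{Sharp resonances of arbitrary finite covers of convex co-compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic surfaces, Resonances, Selberg zeta functions, Schreier graphs, Alon--Boppana bound}

\begin{abstract}
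Let $X$ be a non-elementary convex co-compact hyperbolic surface whose limit set has dimension $\delta$. We show that there is $\epsilon_0>0$ such that, for \emph{every} finite cover of $X$, the resonances in $\{\Re s>\delta-\epsilon_0\}$ are real, and their distances to $\delta$ are comparable to the small eigenvalues of the Schreier graph. They obey a Weyl law along every Benjamini--Schramm convergent sequence of covers. We then prove a sharp Alon--Boppana theorem: every cover of degree $n$ has at least $c(\epsilon)n$ resonances within $\epsilon$ of the segment $[\delta/2,\delta]$. In particular, the low frequency spectral gap of Calder\'on, Magee and Naud for random covers is optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

Two classical principles describe the low spectrum of large covers. The first is due to Brooks and Burger \cite{Brooks,Burger}: the first non-zero eigenvalue of a finite cover of a closed manifold is comparable to that of the associated Schreier graph. The second is that expansion has a limit, set by the universal cover. For graphs this is the Alon--Boppana bound. In Serre's form \cite{Serre}, it says that a positive proportion of the adjacency eigenvalues of a $d$-regular graph exceed $2\sqrt{d-1}-\epsilon$. Both principles rest on self-adjointness. We prove their analogues for the resonances of infinite area hyperbolic surfaces.

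Throughout, $X=\Gamma\backslash\hh$ is a non-elementary convex co-compact surface of infinite area. It consists of a compact surface $N$ with geodesic boundary, the Nielsen region, and finitely many funnels. The group $\Gamma$ is free of rank $r\geq2$, and its limit set $\Lambda$ has dimension $\delta\in(0,1)$. The resolvent of the positive Laplacian,
$$R(s)=(\Delta-s(1-s))^{-1}:C_0^\infty(X)\to C^\infty(X),$$
extends meromorphically to $\C$, and its poles are the \emph{resonances}. They form a set $\Res_X$, always counted with multiplicity. The point $\delta$ is a simple resonance, and there is none with $\Re s>\delta$. We refer to \cite{Borthwick} for these facts. By \cite{Naud05}, the number
$$\gap(X)=\inf\{\delta-\Re s:\ s\in\Res_X,\ s\neq\delta\}$$
is positive. All finite covers of $X$ have the same $\delta$.

Our starting point is a theorem of Naud \cite{Naud18}, see also Jakobson--Naud--Soares \cite{JNS}. For certain sequences of \emph{abelian} covers, the resonances in a uniform strip to the left of $\{\Re s=\delta\}$ are real, they equidistribute along a subsequence, and their number is proportional to the degree. The proof factors the zeta function over characters and shows that each factor has at most one zero in the strip.

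Less is known for other covers. Oh and Winter \cite{OW} obtained a uniform gap for congruence covers. Magee and Naud \cite{MN} found a strip which is free of resonances at high frequency for all covers. Soares \cite{Soares} enlarged it to a region which pinches only at $s=\delta$. He also proved that a cover whose Schreier graph is a two-sided $\epsilon$-expander has no new resonance with $\Re s>\delta-e^{-c/\epsilon}$. When $\delta>1/2$ the resonances near $\delta$ come from $L^2$-eigenvalues, and the method of Brooks and Burger applies \cite{BGS}.

Fix a symmetric set $S$ of Schottky generators. Let $\Gamma'<\Gamma$ be a subgroup of finite index $n$, not necessarily normal, and let $X'=\Gamma'\backslash\hh$. Its Schreier graph has vertex set $\Gamma'\backslash\Gamma$, with $a$ joined to $a\gamma$ for $\gamma\in S$. Let $0=\lambda_0<\lambda_1\leq\dots\leq\lambda_{n-1}$ be the eigenvalues of the combinatorial Laplacian, and set
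$$M_{X'}(x)=\#\{k:\ \lambda_k<x\}.$$

\begin{thm}\label{main1}
There exist $\epsilon_0\in(0,\delta)$ and $C\geq1$, depending only on $(\Gamma,S)$, such that the following holds for every finite cover $X'$ of $X$.
\begin{enumerate}
\item All resonances of $X'$ with $\Re s>\delta-\epsilon_0$ are real.
\item For all $0<x\leq\epsilon_0$,
\begin{equation}\label{count}
M_{X'}(x/C)\leq\#\Res_{X'}\cap(\delta-x,\delta]\leq M_{X'}(Cx).
\end{equation}
\end{enumerate}
\end{thm}

Since $\lambda_1\leq4r$ and $\gap(X')\leq\gap(X)<\infty$, it follows that
$$\gap(X')\asymp\lambda_1\qquad(n\geq2).$$
Thus a family of covers has a uniform gap if and only if its graphs are expanders. If $h$ is the Cheeger constant of the graph, we also get the Cheeger--Buser inequalities $ch^2\leq\gap(X')\leq Ch$.

Let $\tau_{X'}(\gamma)$ be the proportion of points of $\Gamma'\backslash\Gamma$ fixed by $\gamma$. We call a sequence of covers $X_j$, of degrees $n_j$, \emph{convergent} if $\tau_{X_j}$ has a pointwise limit $\tau$. Every sequence has a convergent subsequence, and Benjamini--Schramm convergent sequences are convergent. By the method of moments, the normalized eigenvalue counting measures of the graphs then converge to a probability measure $\nu_\tau$. We write $X_j\to\hh$ if $\tau(\gamma)=0$ for all $\gamma\neq e$. Let $\mu_j$ be the counting measure of $\Res_{X_j}$ divided by $n_j$.

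\begin{thm}\label{main2}
Along any convergent sequence, $\mu_j$ converges vaguely on $\{\Re s>\delta-\epsilon_0\}$ to a measure $\mu_\tau$ which depends only on $\tau$. It is carried by $(\delta-\epsilon_0,\delta]$, and for $0<x\leq\epsilon_0$,
$$\nu_\tau([0,x/C))\leq\mu_\tau((\delta-x,\delta])\leq\nu_\tau([0,Cx)).$$
\end{thm}

For Galois covers, $\tau$ is the indicator function of a normal subgroup $K$, and $\nu_\tau$ is the spectral measure of the Cayley graph of $\Gamma/K$. By Kesten's criterion \cite{Kesten}, $\delta$ lies in the support of $\mu_\tau$ exactly when $\Gamma/K$ is amenable. If $\Gamma/K$ has polynomial growth of degree $d$, the return probability estimates of \cite{VSC} give $\mu_\tau((\delta-x,\delta])\asymp x^{d/2}$. The setting of \cite{Naud18} is $\Gamma/K=\Z^d$. There $\mu_\tau$ is also absolutely continuous, which we do not claim in general.

For expanders, the measure $\mu_\tau$ vanishes near $\delta$. How far to the left must one go to find a number of resonances proportional to the degree in \emph{every} cover? Our main result gives the exact answer.

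\begin{thm}\label{main3}
\begin{enumerate}
\item For every $\epsilon>0$ there is $c=c(\Gamma,\epsilon)>0$ such that every cover $X'$ of degree $n$ satisfies
$$\#\{s\in\Res_{X'}:\ \operatorname{dist}(s,[\delta/2,\delta])<\epsilon\}\geq cn.$$
\item Assume that $X_j\to\hh$. Then for every $\epsilon>0$,
$$\liminf_{j\to\infty}\frac1{n_j}\#\{s\in\Res_{X_j}\setminus\R:\ |s-\delta/2|<\epsilon\}>0.$$
Every other point of $(-1,\infty)$ has a complex neighbourhood containing only $o(n_j)$ resonances of $X_j$.
\end{enumerate}
\end{thm}

Part (1) is sharp. A compact set contains $O(n)$ resonances, and by part (2) the endpoint $\delta/2$ cannot be increased. Part (1) implies that
$$\limsup_{j\to\infty}\gap(X_j)\leq\delta/2\qquad\text{whenever }n_j\to\infty.$$

Calder\'on, Magee and Naud \cite{CMN} proved that a random cover has, with high probability, no new resonance in a given compact subset of $\{\Re s>\delta/2\}$. This was conjectured to be optimal \cite{MN2,CMN}, on the basis of the Jakobson--Naud conjecture \cite{JN}. Theorem \ref{main3} confirms it: with high probability, any fixed disc centred at $\delta/2$ contains at least $cn$ new resonances. Earlier existence results for resonances of large non-abelian covers concern congruence covers \cite{JNS} and covers with large systole \cite{Soares2}. We do not prove the Jakobson--Naud conjecture itself, which concerns high frequencies on a fixed surface. Nor do we obtain resonances near $\delta/2+it$ for a prescribed $t\neq0$.

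The plan is as follows. In \S2 we deduce the theorems from four propositions, using the Selberg zeta function. In \S3 we replace the funnels by a boundary condition. This gives a holomorphic family of forms $q_s$ on the Nielsen region, which is Hermitian for real $s$ even when $s\leq1/2$. We study it near $s=\delta$ in \S4. In \S5 we show that on the universal cover it is coercive for every real $s>-1$ other than $\delta/2$. Sequences which do not converge to $\hh$ are treated in \S6, and intermediate frequencies in \S7. The form $q_s$ plays the role of the Bethe Hessian of a graph. McKenzie \cite{McKenzie} recently used that matrix to prove an Alon--Boppana bound for the non-backtracking operator of graphs converging to a Galton--Watson tree.

Constants $c,C>0$ never depend on the cover.

\section{Covers and zeta functions}

\subsection{Schottky groups}
By \cite{Button}, we may assume that $S=\{\gamma_1,\dots,\gamma_{2r}\}$, with $\gamma_{i+r}=\gamma_i^{-1}$ and $\gamma_i(\D_i)=\widehat\C\setminus\overline{\D_{i+r}}$. Here the $\D_i$ are open discs centred on $\R$ with disjoint closures, and indices are taken modulo $2r$.

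Let $\Nt\subset\hh$ be the convex hull of $\Lambda$. The compact convex polygon $\Phi=\Nt\setminus\bigcup_i\D_i$ is a fundamental domain for $\Nt$. The Nielsen region $N'=\Gamma'\backslash\Nt$ of $X'$ is tiled by $n$ copies of $\Phi$, glued along the edges of the Schreier graph. We fix $\chi\in C_0^\infty(\Nt)$ with $\sum_{\gamma\in\Gamma}\chi\circ\gamma^{-1}=1$. Functions in $C_0^\infty(\Nt)$ need not vanish on $\partial\Nt$.

Fix $o\in\Phi$, put $d(\gamma)=\operatorname{dist}(o,\gamma o)$, and let $|\gamma|$ be the word length. The Morse lemma gives
\begin{equation}\label{add}
d(a)\geq c|a|-C,\qquad d(ab)\geq d(a)+d(b)-C\ \text{ if }|ab|=|a|+|b|.
\end{equation}
Sullivan's shadow lemma gives, for all $l\geq1$ and all $i$,
\begin{equation}\label{shadow}
c\leq\sum_{|b|=l,\ b\text{ begins with }\gamma_i}e^{-\delta d(b)}\leq C.
\end{equation}
Hence for each $\sigma>\delta$ there are $c,C>0$ with
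\begin{equation}\label{decay}
\sum_{|b|=l}e^{-\sigma d(b)}\leq Ce^{-cl}.
\end{equation}

\subsection{Selberg's zeta function and limit measures}
The Selberg zeta function $Z_{X'}$ is entire. Its zeros are the resonances, with their multiplicities, together with \emph{topological zeros} of order $(2k+1)(r-1)n$ at $s=-k$ for $k=0,1,\dots$; see \cite{PP} and \cite[Theorem 10.1]{Borthwick}.

Let $\rho$ be the representation $(\rho(\gamma)f)(a)=f(a\gamma)$ on $V=\ell^2(\Gamma'\backslash\Gamma)$. On the Bergman space of $V$-valued functions on $\bigcup_i\D_i$, set
$$\lt_{s,\rho}F(z)=\sum_{k\neq i}\gamma_k'(z)^s\rho(\gamma_k)^{-1}F(\gamma_kz),\qquad z\in\D_i.$$
Then $Z_{X'}(s)=\det(1-\lt_{s,\rho})$, see \cite[\S4]{MN}. This operator is a sum of $2r$ trace class operators, independent of the cover, each tensored with a unitary $n\times n$ matrix. Therefore $\log|Z_{X'}|\leq Cn$ on each compact set. For $\Re s>\delta$ the Euler product gives $\log Z_{X'}=-n\Psi_{\tau_{X'}}$, where
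$$\Psi_\tau(s)=\sum_{[\gamma]}\sum_{k\geq1}\frac{\tau(\gamma^k)}{k}\,\frac{e^{-sk\ell(\gamma)}}{1-e^{-k\ell(\gamma)}}.$$
Here $[\gamma]$ runs over the primitive conjugacy classes of $\Gamma$, and $\ell$ is the translation length.

Along a convergent sequence, the subharmonic functions $n_j^{-1}\log|Z_{X_j}|$ are locally uniformly bounded above, and they converge on $\{\Re s>\delta\}$. They are therefore precompact in $L^1_{\rm loc}(\C)$ \cite[Theorem 4.1.9]{Hormander}. Let $\psi$ be a subharmonic limit along a subsequence. Then $\mu_j$ converges vaguely along that subsequence to a measure $\mu$, which we call a \emph{limit measure}. We have
\begin{equation}\label{psi}
\psi=-\Re\Psi_\tau\quad\text{on }\{\Re s>\delta\}.
\end{equation}
On $\{\Re s>-1\}$, the Riesz measure of $\psi$ is the sum of $\mu$ and an atom of mass $r-1$ at $0$.

\subsection{Four propositions and the proof of the theorems}

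\begin{propo}\label{near}
There exist $\eta,C>0$ such that, for every finite cover, the resonances with $|s-\delta|<\eta$ are real and \eqref{count} holds for $0<x<\eta$.
\end{propo}

\begin{propo}\label{away}
For every $\eta>0$ there is $\epsilon>0$ such that no finite cover has a resonance with $\Re s>\delta-\epsilon$ and $|\Im s|\geq\eta$.
\end{propo}

\begin{propo}\label{few}
If $X_j\to\hh$, then every $\sigma\in(-1,\infty)\setminus\{\delta/2\}$ has a complex neighbourhood containing $o(n_j)$ resonances of $X_j$.
\end{propo}

\begin{propo}\label{diverge}
If the limit $\tau$ of a convergent sequence satisfies $\tau(g)>0$ for some $g\neq e$, then the series $\Psi_\tau(\sigma)$ diverges for $0<\sigma<\delta/2$.
\end{propo}

Proposition \ref{away} is due to Soares \cite{Soares}. We include a short, different proof. Theorem \ref{main1} follows at once from Propositions \ref{near} and \ref{away}.

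\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main1}, every limit $\psi$ is harmonic on the connected open set $\{\Re s>\delta-\epsilon_0\}\setminus(\delta-\epsilon_0,\delta]$. By \eqref{psi}, it is determined there by $\tau$. So $\tau$ determines $\psi$ almost everywhere on the half-plane, and hence determines its Riesz measure there. This proves convergence of the whole sequence. Passing to the limit in \eqref{count} gives the inequalities for all but countably many $x$, and they extend to all $x$ by left continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We claim that \emph{the support of every limit measure $\mu$ meets $[\delta/2,\delta]$}. Suppose not. Then $\psi$ is harmonic on a convex neighbourhood of $[\delta/2,\infty)$, and by \eqref{psi} the function $\Psi_\tau$ continues holomorphically to this neighbourhood.

Assume first that $\tau(g)>0$ for some $g\neq e$. By Proposition \ref{diverge}, the abscissa of convergence of $\Psi_\tau$ lies in $[\delta/2,\delta]$. The coefficients of this Dirichlet series are non-negative, so by Landau's theorem the abscissa is a singular point. This is a contradiction.

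Otherwise $X_j\to\hh$. By Proposition \ref{few}, $\mu$ then vanishes on a convex open neighbourhood $U$ of $[0,\delta+1]$. Thus $\psi$ is harmonic on the connected set $U\setminus\{0\}$. Since $\Psi_\tau=0$, it vanishes there identically. This contradicts the atom of mass $r-1>0$ at $0$, and the claim is proved.

If (1) failed, there would be an open neighbourhood $U$ of $[\delta/2,\delta]$ and a convergent sequence with $\mu_j(U)\to0$. Any limit measure would vanish on $U$, contrary to the claim.

The last assertion of (2) is Proposition \ref{few}. Together with the claim, it shows that the support of every limit measure meets $(-1,\infty)$ exactly at $\delta/2$. By harmonic continuation, $\psi=0$ on $(\delta/2,\infty)$. Upper semicontinuity gives $\psi(\delta/2)\geq0$, so $\mu$ has no atom at $\delta/2$. Hence every limit measure gives positive mass to the open set $\{|s-\delta/2|<\epsilon\}\setminus\R$, and (2) follows.
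\end{proof}

\section{Reduction to the Nielsen region}

\subsection{The forms $q_s$}
Near a boundary geodesic of $N'$ or $\Nt$ we use Fermi coordinates $(t,x)$. The metric is $dt^2+\cosh^2t\,dx^2$, and $t>0$ is the outer side. Put $D_x=-i\partial_x$. With $\EG$ denoting Euler's function, define for $\Re s>-1$ and $k\in\R$
$$m_s(k)=2\,\frac{\EG(\frac{s+1+ik}2)\,\EG(\frac{s+1-ik}2)}{\EG(\frac{s+ik}2)\,\EG(\frac{s-ik}2)}.$$
This is holomorphic in $s$, even in $k$, and non-negative for real $s$. Stirling's formula gives, locally uniformly in $s$,
\begin{equation}\label{stirling}
m_s(k)=|k|+O(1),\qquad\partial_km_s(k)=O(1).
\end{equation}
By Cauchy's estimates, $\dot m_s=\partial_sm_s$ is bounded and Lipschitz in $k$. Dots will always denote derivatives in $s$.

The boundary of $N'$ has a collar of fixed width. Fourier analysis in this collar gives the uniform trace inequalities
\begin{equation}\label{trace}
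\begin{split}
\langle(1+|D_x|)u,u\rangle_{\partial N'}&\leq C\|u\|_{H^1}^2,\\
\langle\min(D_x^2,|D_x|)u,u\rangle_{\partial N'}&\leq C\|\nabla u\|^2.
\end{split}
\end{equation}
On $H^1(N')$ we define
$$q_s(u,v)=\int_{N'}\big(\nabla u\cdot\nabla\bar v-s(1-s)u\bar v\big)+\int_{\partial N'}(m_s(D_x)u)\,\bar v,$$
and we write $q_s(u)=q_s(u,u)$. These forms are holomorphic in $s$. They are bounded uniformly in the cover and locally uniformly in $s$, and $q_{\bar s}(u)=\overline{q_s(u)}$. The same definitions and bounds apply on $\Nt$.

Fix $s_0\in\{-1/2,2\}$. Then $q_{s_0}$ is an inner product, uniformly equivalent to that of $H^1(N')$. On the resulting Hilbert space, define $A(s)=1+K(s)$ by
$$q_s(u,v)=q_{s_0}(A(s)u,v).$$
Then $K(s_0)=0$, and locally uniformly in $s$,
\begin{equation}\label{HS}
\|K(s)\|\leq C,\qquad\|K(s)\|_{\rm HS}^2\leq Cn.
\end{equation}
Indeed, by \eqref{stirling} we have $K(s)=\iota^*L(s)\iota$, where $L(s)$ is uniformly bounded and $\iota:H^1(N')\to L^2(N')\oplus L^2(\partial N')$ is the natural map. The map $\iota$ factors through the direct sum of $n$ copies of $H^1(\Phi)\to L^2(\Phi)\oplus L^2(\partial\Phi)$, whose $l$-th singular value is $O(l^{-1/2})$. So the fourth powers of the singular values of $\iota$ have sum $O(n)$, which gives \eqref{HS}.

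Let $P(\cdot,\xi)$ be the Poisson kernel, so that $\Delta P^s=s(1-s)P^s$. Suppose that $\xi\in\partial\hh$ lies strictly on the side $t<0$ of a geodesic. After a translation in $x$, the function $P(\cdot,\xi)^s$ is a multiple of
$$p_s(t,x)=(\cosh t\cosh x+\sinh t)^{-s}.$$
For $\Re s>0$, the Fourier transform of $(\cosh x)^{-s}$ is
$$2^{s-1}\,\EG(\tfrac{s+ik}2)\,\EG(\tfrac{s-ik}2)/\EG(s).$$
Since $-\partial_tp_s(0,x)=s(\cosh x)^{-s-1}$, we obtain
\begin{equation}\label{bc}
-\partial_tp_s=m_s(D_x)p_s\quad\text{on }\{t=0\}.
\end{equation}

We write $\det_2$ for the regularized determinant of Hilbert--Schmidt perturbations of the identity.

\begin{lem}\label{reduction}
The resonances of $X'$ in $\{\Re s>-1\}$ are the zeros of $\det_2A(s)$, with the same multiplicities. The multiplicity of a real resonance $\zeta>-1$ equals $\dim\ker A(\zeta)$ if and only if $\dot q_\zeta$ is non-degenerate on $\ker A(\zeta)$.
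\end{lem}

\begin{proof}
Let $R_F(s)$ be the Dirichlet resolvent of the funnels. For a funnel with boundary length $\ell$, its poles lie at $-1-2j+2\pi ik/\ell$ with $j\geq0$ and $k\in\Z$ \cite[Chapter 5]{Borthwick}. So it is holomorphic for $\Re s>-1$. By elliptic regularity, we may regard all resolvents as maps $H^{-1}_{\rm comp}\to H^1_{\rm loc}$.

Let $u\mapsto\tilde u$ be an extension operator from $H^1(N')$ to $H^1_{\rm comp}(X')$, and set
$$E(s)u=\tilde u-R_F(s)(\Delta-s(1-s))\tilde u.$$
For $\Re s>1$, this is the unique $H^1$ extension of $u$ which solves $(\Delta-s(1-s))v=0$ in the funnels. The $H^1$ solution with frequency $k$ is a multiple of $\int e^{iky}p_s(t,x-y)\,dy$. So \eqref{bc} gives $-\partial_tE(s)u=m_s(D_x)u$ at $t=0^+$.

Still for $\Re s>1$, the space $H^1(X')$ is the direct sum of the range of $E(s)$ and the space $H_0^1$ of the funnels. Let $Q(s):H^1(N')\to H^1(N')^*$ be the operator of the form $q_s$, and let $J$ denote restriction to $N'$. Green's formula gives
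$$R(s)=R_F(s)+E(s)Q(s)^{-1}E(\bar s)^*,\qquad Q(s)^{-1}=JR(s)J^*.$$
By the analytic Fredholm theorem, both identities extend meromorphically to $\Re s>-1$.

To compare multiplicities, define the \emph{degree} at $\zeta$ of a meromorphic family $T(s)$ as the dimension of the space of principal parts of $T(s)f(s)$, where $f$ is holomorphic near $\zeta$. The degree does not increase when $T$ is multiplied by holomorphic families, or when one is added to it. Hence $R$, $Q^{-1}$ and $A^{-1}$ have the same degree. A Schur complement reduces $A(s)$ near $\zeta$ to a finite matrix. The Smith normal form of this matrix shows that the degree of $A^{-1}$ is the order of vanishing of $\det_2A$.

If $\zeta\neq1/2$, use the coordinate $z=s(1-s)-\zeta(1-\zeta)$. By \cite[Chapter 8]{Borthwick}, the principal part of $R$ is a finite sum
$$\sum_{i\geq1}z^{-i}(\Delta-\zeta(1-\zeta))^{i-1}R_1,$$
where $R_1$ commutes with $\Delta$ and its rank is the multiplicity of $\zeta$. The principal parts of $Rf$ are therefore exactly the sums $\sum_iz^{-i}(\Delta-\zeta(1-\zeta))^{i-1}g$ with $g$ in the range of $R_1$. So the degree equals the multiplicity. At $\zeta=1/2$ the pole is at most simple, since $1/4$ is not an eigenvalue, and both numbers equal the rank of the residue.

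Finally, if $\zeta$ is real then $A(\zeta)$ is self-adjoint, and the Schur complement on its kernel is $(s-\zeta)\dot q_\zeta+O((s-\zeta)^2)$. This gives the last assertion.
\end{proof}

\subsection{A ground state representation}

\begin{lem}\label{levy}
For $s\geq0$ there is an even function $\kappa_s\geq0$, with $\int\min(1,h^2)\kappa_s(h)\,dh<\infty$, such that on each boundary geodesic
$$\langle m_s(D_x)u,u\rangle=m_s(0)\int|u|^2dx+\frac12\int\!\!\int_\R|u(x+h)-u(x)|^2\kappa_s(h)\,dh\,dx.$$
\end{lem}

\begin{proof}
Put $b_j=s+2j+1$. Gauss's product formula gives
$$m_s(k)=\lim_{L\to\infty}2L\prod_{j=0}^L\frac{k^2+(s+2j)^2}{k^2+b_j^2}.$$
As functions of $k^2$, these products have interlacing zeros and poles. Each is therefore its value at $0$ plus a positive combination of the functions $k^2/(k^2+b_j^2)$. In the limit,
$$m_s(k)=m_s(0)+c_\infty k^2+\sum_jc_j\frac{k^2}{k^2+b_j^2},$$
with $c_\infty,c_j\geq0$ and $\sum c_jb_j^{-2}<\infty$. By \eqref{stirling}, $c_\infty=0$. Taking $\kappa_s(h)=\frac12\sum c_jb_je^{-b_j|h|}$, we get
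$$m_s(k)=m_s(0)+\int(1-\cos kh)\kappa_s(h)\,dh.$$
Plancherel's formula concludes the proof.
\end{proof}

We shall use two kinds of positive solutions $w$ of
\begin{equation}\label{sol}
\Delta w=s(1-s)w,\qquad-\partial_tw=m_s(D_x)w\ \text{ on the boundary}.
\end{equation}
\begin{itemize}
\item On $\Nt$, for $s\geq0$, take $w=P(\cdot,\xi)^s$, where $\xi\in\Lambda$ is not one of the countably many endpoints of boundary geodesics. Then \eqref{sol} follows from \eqref{bc} if $s>0$, and from $m_0(0)=0$ if $s=0$.
\item On $N'$, for $s=\delta$, take the Patterson eigenfunction $\varphi$. It is the integral of $P(\cdot,\xi)^\delta$ against the Patterson--Sullivan measure, and it is $\Gamma$-invariant. That measure has no atoms, so \eqref{sol} follows by integrating the previous case.
\end{itemize}

The next identity is a ground state representation, of the kind used for non-local forms in \cite{FS}.

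\begin{lem}\label{ground}
In both cases, for smooth compactly supported $v$,
$$q_s(wv)=\int w^2|\nabla v|^2+\frac12\int_\partial\!\int_\R w(x)w(x+h)|v(x+h)-v(x)|^2\kappa_s(h)\,dh\,dx.$$
\end{lem}

\begin{proof}
By Green's formula and \eqref{sol},
$$q_s(wv)=\int w^2|\nabla v|^2+\langle m_s(D_x)(wv),wv\rangle-\langle m_s(D_x)w,w|v|^2\rangle.$$
Apply Lemma \ref{levy} in polarized form, together with the identity
$$|w_1v_1-w_2v_2|^2-(w_1-w_2)(w_1|v_1|^2-w_2|v_2|^2)=w_1w_2|v_1-v_2|^2.\qedhere$$
\end{proof}

\section{Resonances near $\delta$}

In this section we prove Proposition \ref{near}. Put $a_s(v)=q_s(\varphi v)$. Multiplication by $\varphi^{\pm1}$ is uniformly bounded on $H^1(N')$. Since $m_\delta(k)-m_\delta(0)\leq C\min(k^2,|k|)$, Lemmas \ref{levy} and \ref{ground} together with \eqref{trace} give
\begin{equation}\label{a0}
c\|\nabla v\|^2\leq a_\delta(v)\leq C\|\nabla v\|^2.
\end{equation}

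\begin{lem}\label{deriv}
There is $\beta>0$ such that, uniformly in the cover,
$$\dot a_\delta(v)=\beta\|v\|^2+O(\|v\|_{H^1}\|\nabla v\|).$$
\end{lem}

\begin{proof}
Define $\beta=\dot q_\delta(\varphi)/\operatorname{vol}(N)$, computed on the base $N$. The form $q_s$ is positive definite for $s>1$, and it is non-degenerate for $s>\delta$ by Lemma \ref{reduction}. By continuity it is positive for all $s>\delta$. Since $q_\delta(\varphi)=0$, we get $\beta\geq0$. The kernel of $q_\delta$ is $\C\varphi$ by \eqref{a0}, and $\delta$ is a simple resonance. So Lemma \ref{reduction} gives $\beta\neq0$.

On a boundary geodesic of $N$, write $\varphi=\sum_\omega\varphi_\omega e^{i\omega x}$, with $\sum|\varphi_\omega|<\infty$. On each of its lifts,
$$\dot m_\delta(D_x)(\varphi v)-v\,\dot m_\delta(D_x)\varphi=\sum_\omega\varphi_\omega e^{i\omega x}\big(\dot m_\delta(D_x+\omega)-\dot m_\delta(\omega)\big)v.$$
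We have $|\dot m_\delta(k+\omega)-\dot m_\delta(\omega)|\leq C\min(1,|k|)$. By \eqref{trace}, the right side is therefore $O(\|\nabla v\|)$ in $L^2(\partial N')$. Hence
$$\dot a_\delta(v)-\beta\|v\|^2=\int|v|^2d\varpi+O(\|v\|_{H^1}\|\nabla v\|),$$
where $\varpi$ is the signed measure
$$\big((2\delta-1)\varphi^2-\beta\big)\,d{\rm vol}+\varphi\,(\dot m_\delta(D_x)\varphi)\,dx|_{\partial N'}.$$
This measure is lifted from $N$, and by the choice of $\beta$ it has total mass zero on each tile. On a tile where $v$ has mean $v_0$, we may thus replace $|v|^2$ by $|v|^2-|v_0|^2$. The Poincar\'e and trace inequalities bound the contribution of the tile by $C\|v\|_{H^1(\Phi)}\|\nabla v\|_{L^2(\Phi)}$. Summing with the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{The resonances are real}
Let $\eta$ be small, and let $s$ be a resonance with $|s-\delta|<\eta$. Take any non-zero $v$ in the kernel of $a_s$. By \eqref{a0},
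$$c\|\nabla v\|^2\leq|a_\delta(v)-a_s(v)|\leq C\eta\|v\|_{H^1}^2,$$
so $\|\nabla v\|^2\leq C\eta\|v\|^2$. Lemma \ref{deriv} now gives
\begin{equation}\label{slope}
\Re\dot a_z(v)\geq(\beta-C\sqrt\eta)\|v\|^2>0\qquad\text{for all }|z-\delta|<\eta.
\end{equation}
A holomorphic function on a disc whose derivative has positive real part is injective. The function $z\mapsto a_z(v)$ vanishes at both $s$ and $\bar s$, so $s$ is real. By \eqref{slope} and Lemma \ref{reduction}, the multiplicity of $s$ is $\dim\ker a_s$.

\subsection{Comparison with the Schreier graph}
For real $s$, the forms $a_s$ define an analytic family of self-adjoint operators on $L^2(N')$, bounded below and with compact resolvent. Their eigenvalues form analytic branches \cite[Chapter VII]{Kato}. None is negative at $s=\delta$. By \eqref{slope}, a branch has positive slope wherever it vanishes in $(\delta-\eta,\delta]$. Hence, for $0<x<\eta$,
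\begin{equation}\label{index}
\#\Res_{X'}\cap(\delta-x,\delta]=\#\{\text{negative eigenvalues of }a_{\delta-x}\}.
\end{equation}
After decreasing $\eta$, Taylor's formula, \eqref{a0} and Lemma \ref{deriv} give
\begin{equation}\label{sandwich}
c\|\nabla v\|^2-Cx\|v\|^2\leq a_{\delta-x}(v)\leq C\|\nabla v\|^2-cx\|v\|^2.
\end{equation}

We finish with the discretization of Brooks and Burger. Let $\mathcal E$ be the quadratic form of the graph Laplacian. For $v\in H^1(N')$, let $v^\flat$ be the function on the graph given by the means of $v$ over the tiles. For $f$ on the graph, let $f^\sharp=\sum_{\gamma\in\Gamma}f(\Gamma'\gamma)\,\chi\circ\gamma^{-1}$. The Poincar\'e inequality on one tile and on two adjacent tiles gives
$$\mathcal E(v^\flat)\leq C\|\nabla v\|^2,\qquad\|v\|^2\leq C\|v^\flat\|^2+C\|\nabla v\|^2.$$
Since the translates of $\chi$ sum to $1$, we also have
$$\|\nabla f^\sharp\|^2\leq C\mathcal E(f),\qquad\|f\|^2\leq C\|f^\sharp\|^2+C\mathcal E(f).$$

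Suppose that $a_{\delta-x}(v)<0$. For $\eta$ small, \eqref{sandwich} and the first pair of inequalities give $v^\flat\neq0$ and $\mathcal E(v^\flat)<Cx\|v^\flat\|^2$. Conversely, suppose that $\mathcal E(f)<(x/C')\|f\|^2$ with $C'$ large enough. Then \eqref{sandwich} and the second pair give $a_{\delta-x}(f^\sharp)<0$. The min-max principle and \eqref{index} yield \eqref{count}. This proves Proposition \ref{near}.\qed

\section{A Hardy inequality and covers converging to $\hh$}

\subsection{Coercivity on the universal cover}
The number $\delta/2$ enters through the following lemma. Its two cases mirror the dichotomy between thin and thick boundaries for weighted Hardy inequalities, see \cite{Lehrback}.

\begin{lem}\label{hardy}
Let $\sigma\in(-1,\infty)\setminus\{\delta/2\}$. There is $c>0$ such that $q_\sigma(u)\geq c\|u\|_{H^1}^2$ for all $u\in H^1(\Nt)$.
\end{lem}

\begin{proof}
This is clear for $\sigma<0$, so let $\sigma\geq0$. Take $w=P(\cdot,\xi)^\sigma$ as in Lemma \ref{ground}. Orient the Cayley tree of $\Gamma$ towards the end $\xi$, and let $a^+$ be the neighbour of $a$ in that direction. The descendants of $a$ at depth $l\geq0$ are the elements $ab$ with $b\in B_l(a)$, where $B_l(a)$ is the set of reduced words of length $l$ not beginning with $a^{-1}a^+$. Since $-\log P(\cdot,\xi)$ is a Busemann function, \eqref{add} gives
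\begin{equation}\label{height}
w(ab\,o)\asymp e^{-\sigma d(b)}w(a\,o),\qquad b\in B_l(a).
\end{equation}

On $\ell^2(\Gamma)$, consider the operator
$$T_\alpha G(a)=\sum_{l\geq0}\sum_{b\in B_l(a)}e^{-\alpha d(b)}G(ab).$$
For fixed $l$, the sets $aB_l(a)$ are pairwise disjoint. So the $l$-th term has norm at most $(\sum_{|b|=l}e^{-2\alpha d(b)})^{1/2}$. By \eqref{decay}, $T_\alpha$ is bounded whenever $\alpha>\delta/2$.

For a finitely supported function $f$ on $\Gamma$, put
$$F(a)=w(ao)|f(a)|,\qquad G(a)=w(ao)|f(a)-f(a^+)|.$$
We claim that $\|F\|_{\ell^2}\leq C\|G\|_{\ell^2}$.

If $\sigma>\delta/2$, write $f(a)$ as the sum of the increments of $f$ along the ray from $a$ to $\xi$. By \eqref{height} we get $F\leq CT_\sigma^*G$, and the claim follows.

If $\sigma<\delta/2$, we sum away from $\xi$ instead. Fix $a$, and take $L$ so large that $f$ vanishes on $aB_L(a)$. For each $b'\in B_L(a)$, bound $|f(a)|$ by the sum of the absolute increments along the path from $a$ to $ab'$. Average these bounds with weights proportional to $e^{-\delta d(b')}$. By \eqref{add} and \eqref{shadow}, the paths through a given vertex $ab$ have total weight at most $Ce^{-\delta d(b)}$. Thus
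$$|f(a)|\leq C\sum_{l\geq1}\sum_{b\in B_l(a)}e^{-\delta d(b)}|f(ab)-f((ab)^+)|.$$
By \eqref{height}, $F\leq CT_{\delta-\sigma}G$. Since $\delta-\sigma>\delta/2$, the claim follows again.

Now let $v\in C_0^\infty(\Nt)$, and let $f(a)$ be the mean of $v$ on $a\Phi$. Since $|\nabla\log w|=\sigma$, the values of $w$ on two adjacent tiles are comparable. The claim and the Poincar\'e inequality give
$$\int w^2|v|^2\leq C\int w^2|\nabla v|^2.$$
By Lemma \ref{ground}, it follows that $\|wv\|_{H^1}^2\leq C\int w^2|\nabla v|^2\leq Cq_\sigma(wv)$. The functions $wv$ are dense in $H^1(\Nt)$.
\end{proof}

\subsection{Passing to finite covers}

\begin{lem}\label{codim}
Let $X_j\to\hh$, with Nielsen regions $N_j$, and let $\sigma\in(-1,\infty)\setminus\{\delta/2\}$. There is $c>0$ such that $q_\sigma(u)\geq c\|u\|_{H^1}^2$ on a closed subspace of $H^1(N_j)$ of codimension $o(n_j)$.
\end{lem}

\begin{proof}
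We may again assume that $\sigma\geq0$. Let $q_\sigma^R\leq q_\sigma$ be the form obtained by restricting the integral in Lemma \ref{levy} to $|h|\leq R$. The difference is at most $C\|u\|_{H^1}^2\int_{|h|>R}\kappa_\sigma$. By Lemma \ref{hardy}, we can fix $R$ and $c_0\in(0,1)$ such that
$$b(u)=q_\sigma^R(u)-c_0\|u\|_{H^1}^2$$
is non-negative on $\Nt$. The form $b^+(u)=b(u)+2\|u\|_{L^2}^2$ is non-negative on every cover.

Let $\mathcal H\subset H^1(\Nt)$ be the space of functions supported in $\operatorname{supp}\chi$. Let $\Gamma'$ be one of the $\Gamma_j$ or the trivial group, and let $\rho$ be the representation on $\ell^2(\Gamma'\backslash\Gamma)$. Define
$$\Pi:\mathcal H\otimes\ell^2(\Gamma'\backslash\Gamma)\to H^1(\Gamma'\backslash\Nt),\qquad\Pi f=\sum_{\gamma\in\Gamma}f_{\Gamma'\gamma}\circ\gamma^{-1}.$$
This map has a uniformly bounded right inverse, given by $f_{\Gamma'\gamma}=\chi\cdot(u\circ\gamma)$. The form $b$ has finite range, so unfolding gives
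$$b(\Pi f)=\langle B(\rho)f,f\rangle,\qquad B(\rho)=\sum_\gamma B_\gamma\otimes\rho(\gamma).$$
The sum is finite, and the bounded operators $B_\gamma$ on $\mathcal H$ do not depend on $\Gamma'$. In the same way, $b^+$ gives operators $B^+(\rho)\geq0$. By Rellich's theorem, each $B_\gamma^+-B_\gamma$ is compact.

Let $g(x)=\max(-x,0)$ and $\eta>0$. We have
$$g(B(\rho))=g(B(\rho))-g(B^+(\rho)).$$
On the right, approximate $g$ by a polynomial, uniformly on an interval containing all the spectra. The result is a finite sum of compact operators tensored with the $\rho(\gamma)$. Approximating these compact operators in turn, we find a finite sum $T(\rho)=\sum T_\gamma\otimes\rho(\gamma)$ such that
$$\|g(B(\rho))-T(\rho)\|\leq\eta\quad\text{for all the }\rho\text{ considered}.$$
Here all the $T_\gamma$ act in one subspace of finite dimension $d_0$, and vanish on its orthogonal complement.

For the regular representation $\rho_\infty$ we have $B(\rho_\infty)\geq0$, so $\|T(\rho_\infty)\|\leq\eta$. Since $n_j^{-1}\operatorname{Tr}\rho_j(\gamma)\to0$ for $\gamma\neq e$, it follows that for every $m\geq1$,
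$$\lim_{j\to\infty}\frac1{n_j}\operatorname{Tr}\big(T(\rho_j)^*T(\rho_j)\big)^m\leq d_0\eta^{2m}.$$
As $m$ is arbitrary, only $o(n_j)$ singular values of $T(\rho_j)$ exceed $2\eta$. Hence $\langle B(\rho_j)f,f\rangle\geq-3\eta\|f\|^2$ on a closed subspace of codimension $o(n_j)$. On the preimage of this subspace under the right inverse of $\Pi$, we have $q_\sigma(u)\geq(c_0-C\eta)\|u\|_{H^1}^2$. It remains to take $\eta$ small.
\end{proof}

\subsection{Proof of Proposition \ref{few}}
For a non-self-adjoint problem, a perturbation of rank $o(n_j)$ can create of the order of $n_j$ zeros. We rule this out by joining $\sigma$ to a point where $A_j$ is the identity, without crossing $\delta/2$.

Take $s_0=-1/2$ if $\sigma<\delta/2$, and $s_0=2$ if $\sigma>\delta/2$. Let $I$ be the segment joining $s_0$ to $\sigma$, and let $A_j=1+K_j$ be the operators of \S3.1 for $X_j$. Choose $\alpha>0$ with $\alpha\|A_j(s)\|\leq1/2$ for all $s\in I$ and all $j$.

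For each $s\in I$ the operator $A_j(s)$ is self-adjoint. By Lemma \ref{codim}, it has $o(n_j)$ eigenvalues below some $c(s)>0$. Moreover $A_j$ is uniformly Lipschitz near $I$. By compactness of $I$, there are $\theta<1$ and a bounded convex open neighbourhood $W$ of $I$ with the following property. Uniformly for $s\in W$, the operator $1-\alpha A_j(s)$ is the sum of an operator of norm at most $\theta$ and an operator of norm $O(1)$ and rank $o(n_j)$.

Fix $m\geq1$, and consider the holomorphic family
$$F_j(s)=K_j(s)(1-\alpha A_j(s))^m.$$
The second factor is an operator of norm at most $\theta^m$ plus one of bounded norm and rank $o(n_j)$. By \eqref{HS},
$$\sup_W\|F_j\|_{\rm HS}^2\leq C\theta^{2m}n_j+o(n_j),$$
where $C$ does not depend on $m$.

The polynomial $1+(x-1)(1-\alpha x)^m$ equals $0$ at $x=0$ and $1$ at $x=1$. Hence $1+F_j=A_jA_j'$, where $A_j'-1$ is a holomorphic family of Hilbert--Schmidt operators. So $f_j=\det_2(1+F_j)$ is divisible by $\det_2A_j$. By Lemma \ref{reduction}, it vanishes at each resonance in $W$, to an order at least the multiplicity. We also have
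$$f_j(s_0)=1,\qquad\log|f_j|\leq\tfrac12\|F_j\|_{\rm HS}^2.$$
Map $W$ conformally to the unit disc, sending $s_0$ to $0$, and apply Jensen's formula. For every compact $W'\subset W$ we get
$$\limsup_{j\to\infty}\frac1{n_j}\#\Res_{X_j}\cap W'\leq C(W')\,\theta^{2m}.$$
Letting $m\to\infty$ completes the proof.\qed

\section{Covers with many short geodesics}

We prove Proposition \ref{diverge}. For related results on regular graphs and on invariant random subgroups, see \cite{AGV,GL}.

Since $\tau$ is a class function, we may take $g$ cyclically reduced. Put
$$g_h=ghgh^{-1},\qquad\Sigma_l=\sum_{|h|=l}e^{-\delta d(h)}\tau(g_h).$$

We first show that $\Sigma_l$ does not tend to $0$. Let $Y_a\subset\Gamma_j\backslash\Gamma$ be the fixed set of $aga^{-1}$. It has density $\tau_{X_j}(g)$. The set $Y_a\cap Y_b$ is fixed by $aga^{-1}bgb^{-1}$, which is conjugate to $g_{a^{-1}b}$. Apply the Cauchy--Schwarz inequality to $\sum_{|a|=L}e^{-\delta d(a)}\mathbf 1_{Y_a}$, and let $j\to\infty$. By \eqref{shadow},
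$$c\,\tau(g)^2\leq\sum_{|a|=|b|=L}e^{-\delta d(a)-\delta d(b)}\,\tau(g_{a^{-1}b}).$$
Write $a=ua'$ and $b=ub'$, where $u$ is the longest common prefix. The word $h=(a')^{-1}b'$ is reduced, of even length $2l$, and it determines $a'$ and $b'$. By \eqref{add}, $d(a)+d(b)\geq2d(u)+d(h)-C$. Summing over $u$ with \eqref{decay}, we get
$$c\,\tau(g)^2\leq C\sum_{l=0}^Le^{-c(L-l)}\Sigma_{2l}\qquad\text{for all }L.$$
Hence $\Sigma_l\not\to0$.

We next compare $\Sigma_l$ with $\Psi_\tau$. Let $\mathfrak a$ be the axis of $g$ in the Cayley tree. It passes through $e$. Let $|h|=l\geq1$. If $\mathfrak a$ meets $h\mathfrak a$, then $h=uv^{-1}$ with $u,v\in\mathfrak a$ of length at most $l$. There are $O(l^2)$ such elements $h$.

Otherwise $h=uh_0v^{-1}$, with $u,v$ as before, where $h_0$ labels the shortest path from $\mathfrak a$ to $h\mathfrak a$. Then $g_h$ is conjugate to the cyclically reduced word
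$$(u^{-1}gu)\,h_0\,(v^{-1}gv)\,h_0^{-1},$$
in which the two bracketed factors are cyclic permutations of $g$. This word is non-trivial and has length $O(l)$. Its conjugacy class therefore determines $h_0$ up to $O(l)$ choices, and $h$ up to $O(l^3)$ choices. The class is the $k$-th power of a primitive class, with $k=O(l)$.

Finally, $\ell(g_h)\leq2d(h)+2d(g)$. For $0<\sigma<\delta/2$, this and \eqref{add} give
$$e^{-\delta d(h)}\leq Ce^{-cl}e^{-\sigma\ell(g_h)}.$$
Altogether, with constants depending on $g$ and $\sigma$,
$$\Sigma_l\leq Cl^4e^{-cl}\,(1+\Psi_\tau(\sigma)).$$
Since $\Sigma_l\not\to0$, we must have $\Psi_\tau(\sigma)=\infty$.\qed

\section{Resonances near the line $\{\Re s=\delta\}$}

It remains to prove Proposition \ref{away}. We use the following result.

\begin{thm}[Magee--Naud {\cite[Theorem 1.10]{MN}}]
There exist $\epsilon_\Gamma,T_\Gamma>0$ such that no finite cover of $X$ has a resonance with $\Re s\geq\delta-\epsilon_\Gamma$ and $|\Im s|\geq T_\Gamma$.
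\end{thm}

Suppose that Proposition \ref{away} fails. By this theorem, there are covers $X_j$ with resonances $s_j\to\delta+it$, where $t\in\R\setminus\{0\}$. Choose $F_j\neq0$ with $\lt_{s_j,\rho_j}F_j=F_j$. By this equation, $F_j$ extends holomorphically past the closed discs.

Put $I_i=\overline{\D_i}\cap\R$ and $I=\bigcup_iI_i$. The Ruelle--Perron--Frobenius theorem provides a positive $h\in C^1(I)$ fixed by the untwisted transfer operator at $s=\delta$. Let $G_j=F_j/h$, normalized so that $\sup_I\|G_j\|=1$. For $x\in I_i$ and $l\geq1$,
\begin{equation}\label{eigen}
G_j(x)=\sum_\gamma p_\gamma(x)\,\gamma'(x)^{s_j-\delta}\rho_j(\gamma)^{-1}G_j(\gamma x).
\end{equation}
Here $\gamma$ runs over the reduced words of length $l$ which do not end with $\gamma_i$; we call them admissible. The weights $p_\gamma=(\gamma')^\delta\,(h\circ\gamma)/h$ are positive and sum to $1$.

The derivatives $\gamma'$ tend to $0$ uniformly as $l\to\infty$. Differentiating \eqref{eigen} for one large $l$ therefore gives $\|G_j'\|_\infty\leq C+\frac12\|G_j'\|_\infty$. So the $G_j$ are uniformly Lipschitz. Along a subsequence, the scalar functions $\langle G_j(x),G_j(y)\rangle$ converge uniformly on $I\times I$ to a continuous function $k(x,y)$.

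The function $f(x)=k(x,x)^{1/2}$ has maximum $1$, attained at some $x_0$, and it satisfies $f\leq\sum p_\gamma\,f\circ\gamma$. Hence $f(\gamma x_0)=1$ for all admissible $\gamma$. These points accumulate on all of $\Lambda$, so $f=1$ on $\Lambda$.

Let $x\in\Lambda$. Then \eqref{eigen} writes a vector of norm $1+o(1)$ as a convex combination, with fixed positive weights, of vectors of norm $1+o(1)$. In a Hilbert space this forces
$$\big\|G_j(x)-\gamma'(x)^{it}\rho_j(\gamma)^{-1}G_j(\gamma x)\big\|\to0$$
for each admissible $\gamma$. Fix two distinct points $x,y\in\Lambda\cap I_i$. We obtain
$$k(x,y)=\Big(\frac{\gamma'(x)}{\gamma'(y)}\Big)^{it}k(\gamma x,\gamma y)=\Big|\frac{y-\gamma^{-1}(\infty)}{x-\gamma^{-1}(\infty)}\Big|^{2it}k(\gamma x,\gamma y).$$

Given $\xi\in\Lambda\setminus I_i$, choose admissible words with $|\gamma|\to\infty$ and $\gamma^{-1}(\infty)\to\xi$. Then $|\gamma x-\gamma y|\to0$, so $k(\gamma x,\gamma y)\to1$. It follows that
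$$\Big|\frac{y-\xi}{x-\xi}\Big|^{2it}=k(x,y)\qquad\text{for all }\xi\in\Lambda\setminus I_i.$$
Since $t\neq0$ and $x\neq y$, this equation has at most countably many real solutions $\xi$. But $\Lambda\setminus I_i$ is uncountable. This contradiction proves Proposition \ref{away}.\qed

\end{document}
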